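\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\Heis}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\be}{\mathbf e_1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\car}[1]{\|#1\|_{\mathrm{Car}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}

\title{On densities and uniform rectifiability in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
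We show that uniform rectifiability in codimension one in the Heisenberg group $\Heis^n$, $n\ge1$, is determined by the masses of Kor\'anyi balls. An Ahlfors regular measure of dimension $2n+1$ is uniformly rectifiable if and only if the differences of its density ratios satisfy a square Carleson estimate, and if and only if its support satisfies the weak constant density condition. We also characterize rectifiable measures by the finiteness of the density square function. The results include $\Heis^1$, where the Euclidean characterizations by square sums of $\beta$-numbers and by the Riesz transform are known to fail. The main tool there is a horizontal vector field, supported in a Kor\'anyi ball, whose divergence vanishes on a vertical plane.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a Radon measure on a metric space and let $m>0$. The {\it density difference} and the {\it density square function} of $\mu$ are
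$$
\Delta_\mu(p,r)=\frac{\mu(B(p,r))}{r^m}-\frac{\mu(B(p,2r))}{(2r)^m},
\qquad
S\mu(p)=\left(\int_0^\infty\Delta_\mu(p,r)^2\,\frac{dr}r\right)^{1/2}.
$$
Both vanish on $\spt\mu$ when $\mu$ is {\it uniform}, that is, when $\mu(B(p,r))=cr^m$ for all $p\in\spt\mu$ and $r>0$. We call $\mu$, and also its support, {\it regular} if $C_0^{-1}r^m\le\mu(B(p,r))\le C_0r^m$ for all such $p$ and $r$.

In $\R^d$, Preiss \cite{Pr} proved that a measure with positive and finite $m$-density is rectifiable. His theorem has several quantitative counterparts. David and Semmes \cite{DS} introduced the weak constant density condition and showed that it characterizes uniform rectifiability when $m\in\{1,2,d-1\}$, and Tolsa \cite{To} removed the restriction on $m$. Chousionis, Garnett, Le and Tolsa \cite{CGLT} proved that a regular measure is uniformly rectifiable exactly when
\begin{equation}\label{eq:carleson}
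\int_{B(p_0,R)}\int_0^R\Delta_\mu(p,r)^2\,\frac{dr}{r}\,d\mu(p)\le CR^m
\qquad\text{for all }p_0\in\spt\mu,\ R>0.
\end{equation}
Tolsa and Toro \cite{TT} found the corresponding pointwise characterization of rectifiability.

This paper establishes these characterizations in codimension one in every Heisenberg group. We write points of $\Heis^n=\R^{2n}\times\R$ as $(z,t)$, with $z=(x,y)\in\R^n\times\R^n$. The group law and the Kor\'anyi metric are
\begin{gather*}
(z,t)\cdot(z',t')=(z+z',\,t+t'+2y\cdot x'-2x\cdot y'),\\
d(p,q)=\|p^{-1}\cdot q\|,\qquad \|(z,t)\|^4=|z|^4+t^2 .
\end{gather*}
From now on $m=2n+1$.

The density problem in $\Heis^n$ was opened by Chousionis and Tyson \cite{CT} and by Chousionis, Magnani and Tyson \cite{CMT}. Merlo \cite{Me1,Me2} then proved Preiss' theorem in codimension one. The authors of \cite{CMT} mention uniform rectifiability as an intended application of their expansions for the measure of small balls. Here there is a serious difficulty. The model surfaces of the theory are the intrinsic Lipschitz graphs, and Chousionis, Li and Young \cite{CLY2} found such graphs in $\Heis^1$ on which the square Carleson estimate for $\beta$-numbers fails and the Riesz transform is unbounded on $L^2$. Thus two of the principal Euclidean characterizations are false in $\Heis^1$. Moreover, the Euclidean proof of \eqref{eq:carleson} uses square summable flatness coefficients of just this kind.

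\begin{question}\label{question}
Does \eqref{eq:carleson} characterize uniform rectifiability in $\Heis^n$? Does it even hold on intrinsic Lipschitz graphs in $\Heis^1$?
\end{question}

A regular set $E$ has {\it big pieces} of a class of sets if there is $\theta>0$ such that, for all $p\in E$ and $r>0$, some member $G$ of the class satisfies $\cH^m(E\cap G\cap B(p,r))\ge\theta r^m$. We call $E$ {\it uniformly rectifiable} if it has big pieces of regular sets which have big pieces of intrinsic Lipschitz graphs, all constants being uniform. In Euclidean space this is equivalent to the definition of David and Semmes, see \cite{BHHLN}. The other terms used below are defined in Section \ref{sec:background}.

Our first theorem answers Question \ref{question}.

\begin{theorem}\label{thmA}
Let $n\ge1$ and let $\mu$ be a regular measure on $\Heis^n$ with support $E$. The following are equivalent.
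\begin{itemize}
\item[(1)] $E$ is uniformly rectifiable.
\item[(2)] $\mu$ satisfies \eqref{eq:carleson}.
\item[(3)] The operator $f\mapsto S(f\mu)$ is bounded on $L^2(\mu)$.
\item[(4)] $E$ satisfies the weak constant density condition.
\item[(5)] $E$ satisfies the bilateral weak geometric lemma.
\end{itemize}
\end{theorem}

The second theorem requires no Ahlfors regularity. It extends Merlo's theorem, since the density is not assumed to exist.

\begin{theorem}\label{thmB}
Let $\mu$ be a Radon measure on $\Heis^n$, $n\ge1$, whose lower and upper $m$-densities are positive and finite $\mu$-almost everywhere. The following are equivalent.
\begin{itemize}
\item[(1)] $\mu$ is concentrated on countably many $C^1_{\Heis}$ hypersurfaces.
\item[(2)] $\int_0^1\Delta_\mu(p,r)^2\,\frac{dr}r<\infty$ for $\mu$-almost every $p$.
\item[(3)] $\lim_{r\to0}\Delta_\mu(p,r)=0$ for $\mu$-almost every $p$.
\end{itemize}
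\end{theorem}

Both theorems depend on the following estimate, which is the heart of the paper.

\begin{theorem}\label{thmC}
The graph measure of an intrinsic $L$-Lipschitz graph in $\Heis^n$, $n\ge1$, satisfies \eqref{eq:carleson} with a constant depending only on $n$ and $L$.
\end{theorem}

The closest earlier result outside Euclidean space is due to Merlo, Mourgoglou and Puliatti \cite{MMP}, who proved the implication (4)$\Rightarrow$(5) of Theorem \ref{thmA} in parabolic space. Quantitative rectifiability in $\Heis^n$ has recently been related to singular integrals and harmonic functions in \cite{HJ,Cao,UR}. For $n\ge2$, an equivalence between uniform rectifiability and the bilateral weak geometric lemma is recorded in \cite[Theorem 1.7]{UR}. Our results are limited to codimension one, and we do not advance the classification of uniform measures itself. We also leave open whether the lower density hypothesis in Theorem \ref{thmB} can be dropped.

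We now describe the proofs, beginning with Theorem \ref{thmC}. The guiding fact is the expansion in \cite[Theorem 5.1]{CMT}. At a noncharacteristic point of a smooth surface in $\Heis^1$, it shows that the density difference of the surface measure is, to leading order, a multiple of
$$
\bigl(\mathcal H_0^2+\tfrac32\mathcal P_0^2+4\vec e_1(\mathcal P_0)\bigr)r^2,
$$
where $\mathcal H_0$ and $\mathcal P_0$ are the horizontal mean curvature and the imaginary curvature. The only term which is linear in the deviation from a vertical plane is a derivative along the horizontal tangent $\vec e_1$. We prove a version of this fact for nonsmooth graphs, by applying the divergence theorem to the vector field \eqref{eq:field}. The linear part of $\Delta_\mu$ becomes an oscillation of the horizontal normal, which is square summable by orthogonality. What remains is quadratic in the $\beta$-numbers, and so its square is controlled by the exponent $4$ estimate of \cite{CLY3}, which builds on the work of Naor and Young \cite{NY}. The vector field is unbounded at the poles of the ball, and these need a separate multiscale argument. The divergence theorem and vertical oscillations were used on intrinsic graphs, for the Riesz transform, by F\"assler and Orponen \cite{FO}.

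In Theorem \ref{thmA}, the implications (1)$\Rightarrow$(2)$\Leftrightarrow$(3) follow from Theorem \ref{thmC} by Calder\'on--Zygmund theory and David's big pieces method (Section \ref{sec:bigpieces}). For (2)$\Rightarrow$(4)$\Rightarrow$(5) we use the compactness scheme of \cite{To,CGLT} together with Merlo's results on uniform measures (Section \ref{sec:wcd}). For (5)$\Rightarrow$(1) we close the holes of $E$ with spheres, adapting an idea of David and Semmes \cite{DS}, and apply a theorem of F\"assler, Orponen and Rigot \cite{FOR} (Section \ref{sec:semmes}). Theorem \ref{thmB} is proved in Section \ref{sec:rectifiable}, along the lines of \cite{TT}.

\section{Background}\label{sec:background}

Balls $B(p,r)$ are closed. We write $\delta_r(z,t)=(rz,r^2t)$ and $\mu_{p,r}(U)=r^{-m}\mu(p\cdot\delta_rU)$. The horizontal vector fields are $X_i=\partial_{x_i}+2y_i\partial_t$ and $Y_i=\partial_{y_i}-2x_i\partial_t$, and $\nabla_H=(X_1,\dots,X_n,Y_1,\dots,Y_n)$. Unitary rotations of $z$ are isometric automorphisms. A {\it vertical plane} is a set $\{z\cdot e=c\}$ with $|e|=1$, and the distance from $(z,t)$ to it is $|z\cdot e-c|$.

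\subsection{Regular sets and dyadic cubes}

Let $\mu$ be regular with support $E$. Then $\mu$ is comparable to the restriction of $\cH^m$ to $E$. By \cite{Ch}, there are nested partitions $\cD_k$, $k\in\Z$, of almost all of $E$ into {\it cubes}, with the following properties. Each $Q\in\cD_k$ has a size $r_Q=2^k$ and a center $c_Q$ such that
\begin{gather}
E\cap B(c_Q,c_0r_Q)\subset Q\subset B(c_Q,Cr_Q),\notag\\
\mu\{p\in Q:\dist(p,E\setminus Q)\le\tau r_Q\}\lesssim\tau^\eta\mu(Q)\qquad(\tau>0),\label{eq:smallboundary}
\end{gather}
for some $c_0,\eta>0$. Cubes of different generations are regarded as distinct. Numbers $b_Q\ge0$ form a {\it Carleson sequence} if $\sum_{Q\subset Q_0}b_Q\mu(Q)\lesssim\mu(Q_0)$ for all $Q_0$, and a family of cubes is {\it Carleson} if its indicator is. A subset of $E\times(0,\infty)$ is a {\it Carleson set} if \eqref{eq:carleson} holds with its indicator in place of $\Delta_\mu^2$.

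The set $E$ satisfies the {\it weak constant density condition} if there is $C_1$ such that, for each $\eps>0$, all pairs $(p,r)$ outside a Carleson set have the following property: there is a measure $\mu'$ with support $E$, regular with constant $C_1$, such that
\begin{equation}\label{eq:wcd}
|\mu'(B(q,r'))-(r')^m|\le\eps r^m\qquad\text{for all }q\in E\cap B(p,r),\ 0<r'\le r.
\end{equation}
Taking infima over vertical planes $V$, we set
\begin{align*}
\beta(p,r)&=\inf_V r^{-m-1}\int_{B(p,r)}\dist(q,V)\,d\mu(q),\\
b\beta(p,r)&=\inf_V r^{-1}\Bigl(\sup_{E\cap B(p,r)}\dist(\cdot,V)+\sup_{V\cap B(p,r)}\dist(\cdot,E)\Bigr).
\end{align*}
The {\it bilateral weak geometric lemma} is the statement that $\{b\beta>\eps\}$ is a Carleson set for each $\eps>0$.

\subsection{Intrinsic Lipschitz graphs and Semmes surfaces}

Let $\be$ be the first basis vector of $\R^{2n}$, let $W=\{x_1=0\}$, and let $\pi(q)=q\cdot(-x_1(q)\be,0)$ be the projection to $W$ along the integral lines of $X_1$. An {\it intrinsic $L$-Lipschitz graph} is, up to a rotation, a set $\Gamma=\{w\cdot(f(w)\be,0):w\in W\}$ such that
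\begin{equation}\label{eq:cone}
|x_1(p^{-1}\cdot q)|\le L\|\pi(p^{-1}\cdot q)\|\qquad\text{for all }p,q\in\Gamma.
\end{equation}
The function $f$ is then continuous. The {\it graph measure} $\sigma(U)=|\pi(U\cap\Gamma)|$, where $|\cdot|$ is Lebesgue measure on $W$, is regular with a constant depending on $n$ and $L$. Every $C^1_\Heis$ hypersurface is covered by countably many intrinsic Lipschitz graphs. See \cite{FSSC,FS} for these facts.

\begin{theorem}[Chousionis--Li--Young \cite{CLY1,CLY3}]\label{th:CLY}
Let $s=2$ if $n\ge2$ and $s=4$ if $n=1$. On an intrinsic $L$-Lipschitz graph,
$$
\int_{B(p_0,R)}\int_0^R\beta(p,r)^s\,\frac{dr}r\,d\sigma(p)\lesssim_{n,L}R^m\qquad(p_0\in\Gamma,\ R>0).
$$
\end{theorem}

The letter $s$ keeps this meaning throughout. An unbounded closed set $\Sigma$ is a {\it Semmes surface} if $\cH^m(\Sigma\cap B(p,r))\lesssim r^m$ for all balls, and every ball $B(p,r)$ with $p\in\Sigma$ contains two balls of radius comparable to $r$ lying in different components of $\Heis^n\setminus\Sigma$.

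\begin{theorem}[F\"assler--Orponen--Rigot \cite{FOR}]\label{th:FOR}
A Semmes surface is regular and has big pieces of intrinsic Lipschitz graphs, with constants depending only on $n$ and the constants in its definition.
\end{theorem}

We also use that a Kor\'anyi sphere satisfies the same upper bound on $\cH^m$ \cite{CG}, and the same two-ball condition at scales up to a fixed multiple of its radius \cite{MM}.

\subsection{Uniform measures}

A measure is {\it flat} if it is a positive multiple of Lebesgue measure on a vertical plane.

\begin{theorem}[Merlo \cite{Me1}]\label{th:Merlo}
There is $\hbar=\hbar(n)>0$ with the following property. Let $\lambda$ be a uniform measure with $0\in\spt\lambda$ and $\lambda(B(0,1))=1$.
\begin{itemize}
\item[(a)] At $\lambda$-almost every point, all tangent measures of $\lambda$ are flat.
\item[(b)] The measures $\lambda_{0,r}$ converge as $r\to\infty$ to a uniform cone $\lambda_\infty$. If $\int_{B(0,1)}(z\cdot e)^2\,d\lambda_\infty\le\hbar$ for some unit vector $e$, then $\lambda_\infty$ and $\lambda$ are flat.
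\end{itemize}
\end{theorem}

A sequence of regular measures with a common constant, each having $0$ in its support, has a subsequence converging weakly to a regular measure. The supports then converge locally in the Hausdorff sense. We use this without further comment.

\subsection{Square functions}

Fix a Lipschitz function $\varphi$ with $1_{B(0,1/2)}\le\varphi\le1_{B(0,1)}$. For a regular measure $\mu$ and $p\in\spt\mu$, let $A_kf(p)$ be the average of $f$ with respect to $\varphi(\delta_{2^{-k}}(p^{-1}\cdot q))\,d\mu(q)$. We need the following form of a standard almost orthogonality estimate. Its proof is given in Section \ref{sec:orthogonality}.

\begin{lemma}\label{lem:orthogonality}
Let $\mu$ be regular and $0<\rho\le M$. For $k\in\Z$ let $U_kf(p)=\int K_k(p,q)f(q)\,d\mu(q)$, where $K_k$ takes values in a Hilbert space and vanishes when $d(p,q)>4\cdot2^k$. Suppose that $U_k1=0$, that $U_k$ has norm at most $\rho$ on $L^2(\mu)$, and that
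$$
\|K_k(p,q)\|\le M2^{-km},\qquad\|K_k(p,q)-K_k(p,q')\|\le M2^{-km}\bigl(2^{-k}d(q,q')\bigr)^{1/2}.
$$
Then $\sum_k\|U_kf\|_{L^2(\mu)}^2\lesssim\rho^2\log^2(2M/\rho)\,\|f\|^2_{L^2(\mu)}$.
\end{lemma}

The lemma applies, with Hilbert space $L^2([1,4])$ and $\rho=M\approx1$, to
$$
T_kf(p,r)=2^{-km}\int_{B(p,2^kr)}\bigl(f-A_kf(p)\bigr)\,d\mu .
$$
Indeed, the conditions $d(p,q)\le2^kr$ and $d(p,q')\le2^kr$ disagree only for $r$ in an interval of length at most $2^{-k}d(q,q')$. Hence
\begin{equation}\label{eq:Tk}
\sum_k\int\!\!\int_1^4|T_kf(p,r)|^2\,dr\,d\mu(p)\lesssim\|f\|_{L^2(\mu)}^2 .
\end{equation}

\section{Density differences and intrinsic Lipschitz graphs}\label{sec:graphs}

In this section we prove Theorem \ref{thmC}. Implicit constants depend only on $n$ and $L$. Let $\Omega=\{x_1>f\circ\pi\}$. The coordinates $(w,u)\mapsto w\cdot(u\be,0)$ have Jacobian one, so $X_11_\Omega=\sigma$ as distributions. In particular, the construction of $\sigma$ commutes with left translations.

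Let $p\in\Gamma$, $u\ne0$ and $|v|\le c(L)$. By \eqref{eq:cone}, the point $p\cdot(u(\be+v),0)$ is not on $\Gamma$. By continuity in $v$, it lies in $\Omega$ exactly when $u>0$. Hence $(\be+v)\cdot\nabla_H1_\Omega\ge0$ for all such $v$, and it follows that
\begin{equation}\label{eq:normal}
\nabla_H1_\Omega=\nu\sigma,\qquad\nu\cdot\be=1,\qquad|\nu|\lesssim1 .
\end{equation}

For $p\in\Gamma$ and $k\in\Z$ put $a=A_k\nu(p)$ and $e=a/|a|$. Note that $a\cdot\be=1$, so $|a|\ge1$. With $c_n=|W\cap B(0,1)|$, define
$$
\cE_k(p,r)=2^{-km}\int_{B(p,2^kr)}\nu\cdot e\,d\sigma-c_nr^m,\qquad1\le r\le4 .
$$
For any family of functions $g=(g_k(p,r))$ we write
$$
\car{g}^2=\sup_{Q_0}\frac1{\sigma(Q_0)}\sum_{2^k\le r_{Q_0}}\int_{Q_0}\int_1^4|g_k(p,r)|^2\,dr\,d\sigma(p).
$$

\begin{proposition}\label{propC}
$\car{\cE}\lesssim1$.
\end{proposition}

Theorem \ref{thmC} follows quickly from this proposition.

\begin{proof}[Proof of Theorem \ref{thmC}]
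Writing $\nu=a+(\nu-a)$, we obtain
$$
|a|\,2^{-km}\sigma(B(p,2^kr))=c_nr^m+\cE_k(p,r)-T_k\nu(p,r)\cdot e .
$$
Since $|a|\ge1$, for $1\le r\le2$ this gives
$$
|\Delta_\sigma(p,2^kr)|\le\sum_{r'\in\{r,2r\}}\bigl(|\cE_k(p,r')|+|T_k\nu(p,r')|\bigr).
$$
Applying \eqref{eq:Tk} to $\nu1_{B(c_{Q_0},Cr_{Q_0})}$ shows that $\car{T\nu}\lesssim1$. Together with Proposition \ref{propC}, this yields \eqref{eq:carleson}.
\end{proof}

To prove the proposition we compare $\Omega$ with half-spaces. Call a function $\ell(q)=v\cdot z(q)-c$ {\it admissible} if $v\cdot\be=1$ and $|v|\lesssim1$. On the $X_1$-line through $q\in\Gamma$, the set $\Omega\triangle\{\ell>0\}$ is a segment of length $|\ell(q)|$ on which $|\ell|\le|\ell(q)|$. If this line meets $B(p,R)$, where $p\in\Gamma$, then \eqref{eq:cone} gives $d(p,q)\le2(1+L)R$. Therefore
\begin{equation}\label{eq:segments}
\int_{(\Omega\triangle\{\ell>0\})\cap B(p,R)}|\ell|^{i-1}\,dq\le\int_{B(p,2(1+L)R)}|\ell|^i\,d\sigma,\qquad i\ge1 .
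\end{equation}
Also, for every unit vector $v\perp\be$ and every $c\in\R$,
\begin{equation}\label{eq:slab}
\sigma\{q\in B(p,R):|z(q)\cdot v-c|\le\delta R\}\lesssim\delta R^m .
\end{equation}
Indeed, we may take $p=0$, and then $\pi$ preserves $z\cdot v$ and maps $B(0,R)$ into $B(0,2R)$.

The function $\ell_{p,k}(q)=a\cdot(z(q)-z(p))$ is admissible. Fix large constants $A_0\ll A$ depending on $n$ and $L$, write $B_Q=B(c_Q,Ar_Q)$, and let
$$
\gamma_k(p)^s=2^{-k(m+s)}\int_{B(p,A_02^k)}|\ell_{p,k}|^s\,d\sigma .
$$
The next lemma puts Theorem \ref{th:CLY} in the form that we need. We prove it at the end of the section.

\begin{lemma}\label{lem:planes}
There are admissible functions $\ell_Q$ such that the numbers
$$
b_Q=r_Q^{-m-s}\int_{B_Q}|\ell_Q|^s\,d\sigma
$$
form a Carleson sequence. Moreover, $\int_Q\gamma_k^s\,d\sigma\lesssim b_Q\sigma(Q)$ for $Q\in\cD_k$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{propC} for $n\ge2$]
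Fix $p$ and $k$. We use {\it normalized coordinates}, obtained by a translation, a dilation and a rotation, in which $p=0$, $k=0$, and $e$ is the first coordinate direction. Write $x=z\cdot e=\ell_{p,k}/|a|$ and $X=e\cdot\nabla_H$, and put $\chi=1_\Omega-1_{\{x>0\}}$. For a compactly supported Lipschitz horizontal field $F$, \eqref{eq:normal} gives
\begin{equation}\label{eq:divthm}
\int F\cdot\nu\,d\sigma-\int_{\{x=0\}}F\cdot e=-\int\chi\,\dv F\,dq .
\end{equation}

Let $\tau_r$ be the measure on $\partial B(0,r)$ for which $dq=d\tau_r\,dr$. The two hemispheres are the graphs $t=\pm t_0(z,r)$, where $t_0=(r^4-|z|^4)^{1/2}$, and on each of them $d\tau_r=2r^3t_0^{-1}\,dz$. Integrating in the variables other than $x$ shows that $\tau_r\{|x|\le\delta\}\lesssim\delta$ for $1\le r\le4$. Splitting a set $U$ at $|x|=\delta$ and optimizing in $\delta$, we find
\begin{equation}\label{eq:bathtub}
\tau_r(U)^2\lesssim\int_U|x|\,d\tau_r,\qquad\left(\int_U|x|\,d\tau_r\right)^2\lesssim\int_U|x|^3\,d\tau_r .
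\end{equation}

Apply \eqref{eq:divthm} to $F=\int\psi(r)1_{B(0,r)}X\,dr$, for $\psi\in C_c^\infty((1,4))$. Since $\psi$ is arbitrary,
$$
\cE_k(p,r)=\int\chi\,X\|q\|\,d\tau_r(q)\qquad\text{for almost every }r .
$$
As $\bigl|X\|q\|\bigr|\le1$, the estimates \eqref{eq:bathtub} and \eqref{eq:segments} give
$$
\int_1^4\cE_k(p,r)^2\,dr\lesssim\int_{B(0,4)}|x\chi|\,dq\lesssim\gamma_k(p)^2 .
$$
Since $s=2$, Lemma \ref{lem:planes} finishes the proof.
\end{proof}

When $n=1$ the last bound is still true, but only $\gamma_k^4$ is summable. We gain the missing power by adding a tangential component to the vector field.

\begin{proof}[Proof of Proposition \ref{propC} for $n=1$]
We keep the preceding notation. The normalized coordinates are $(x,y,t)$, and $X=\partial_x+2y\partial_t$, $Y=\partial_y-2x\partial_t$. Let $e'$ be the direction of $Y$, so that $a\cdot e'=0$. For $\zeta\in C_c^\infty((-1,1))$ put $\zeta_r(t)=\zeta(t/r^2)$ and
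\begin{equation}\label{eq:field}
F_r=\zeta_r1_{B(0,r)}X+G_rY,\qquad G_r=-\frac{t\,\zeta_r(t)}{\sqrt{r^4-t^2}}\,1_{B(0,r)} .
\end{equation}
On $\partial B(0,r)$ we have $\sqrt{r^4-t^2}=|z|^2$, $X\|q\|=r^{-3}(|z|^2x+yt)$ and $\partial_y\|q\|=r^{-3}|z|^2y$. Hence, as measures,
\begin{align*}
X(\zeta_r1_{B(0,r)})&=2y\,\zeta_r'\,1_{B(0,r)}-\zeta_r\,r^{-3}(|z|^2x+yt)\,\tau_r,\\
YG_r&=\zeta_r\,r^{-3}yt\,\tau_r-2x\,\partial_tG_r .
\end{align*}
The terms containing $yt$ cancel, and so
\begin{equation}\label{eq:div}
\dv F_r=2y\,\zeta_r'\,1_{B(0,r)}-x\bigl(\zeta_r\,r^{-3}|z|^2\,\tau_r+2\,\partial_tG_r\bigr).
\end{equation}
The field $\int\psi(r)F_r\,dr$ is Lipschitz. As before, it follows that \eqref{eq:divthm} holds for $F_r$ for almost every $r$.

Choose a smooth even partition of unity $\sum_{j\ge0}\zeta^j=1$ on $(-1,1)$, where $\zeta^j(u)$ is supported in $\{1-|u|\approx16^{-j}\}$ and has derivative $O(16^j)$. We require $\zeta^j$ to vanish on $[-\frac12,\frac12]$ for $j\ge1$. Let $G^j_r$ be the function in \eqref{eq:field} corresponding to $\zeta^j$. Writing $\rho=2^{-j}$ and $G^j_r=g^j_r(t)1_{B(0,r)}$, we have
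\begin{equation}\label{eq:Gbounds}
\begin{gathered}
|g_r^j|\lesssim\rho^{-2},\qquad|(g^j_r)'|\lesssim\rho^{-6},\\
r^2-|t|\approx\rho^4\ \text{ on }\spt g^j_r,\qquad|z|\lesssim\rho\ \text{ on }\spt G^j_r .
\end{gathered}
\end{equation}
Take $\zeta=\sum_{j\le J}\zeta^j$ in \eqref{eq:div}. The first term then has $L^1$ norm $O(8^{-J})$. Letting $J\to\infty$ in \eqref{eq:divthm}, we obtain for almost every $r$
\begin{equation}\label{eq:decomposition}
|\cE_k(p,r)|\lesssim\int|x\chi|\,d\tau_r+\sum_{j\ge0}|M^j_k(p,r)|+\sum_{j\ge0}|P^j_k(p,r)|,
\end{equation}
where, in normalized coordinates,
$$
M_k^j(p,r)=\int G^j_r\,\nu\cdot e'\,d\sigma,\qquad P_k^j(p,r)=\int x\chi\,d(\partial_tG_r^j).
$$

By \eqref{eq:bathtub} and \eqref{eq:segments},
$$
\int_1^4\left(\int|x\chi|\,d\tau_r\right)^2dr\lesssim\int_{B(0,4)}|x|^3|\chi|\,dq\lesssim\gamma_k(p)^4 .
$$
The measure $|\partial_tG^0_r|$ is at most a constant times $\tau_r+1_{B(0,r)}\,dq$. By \eqref{eq:segments}, it follows that $|P_k^0|\lesssim\int|x\chi|\,d\tau_r+\gamma_k(p)^2$. Thus Lemma \ref{lem:planes} bounds the Carleson norms of $P^0$ and of the first term in \eqref{eq:decomposition}. The other terms are covered by the next two lemmas.

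\begin{lemma}\label{lem:M}
$\car{M^j}\lesssim(j+1)2^{-j}$ for $j\ge0$.
\end{lemma}

\begin{lemma}\label{lem:P}
$\car{P^j}\lesssim2^{-j/12}$ for $j\ge1$.
\end{lemma}

Both bounds are summable in $j$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:M}]
The function $G^j_r$ is invariant under rotations. Define
$$
U_kh(p,r)=2^{-3k}\int G_r^j\bigl(\delta_{2^{-k}}(p^{-1}\cdot q)\bigr)\bigl(h(q)-A_kh(p)\bigr)\,d\sigma(q).
$$
Since $a\cdot e'=0$, we have $|M^j_k|\le|U_k\nu|$. We check the hypotheses of Lemma \ref{lem:orthogonality}, taking $k=0$ by scaling.

Let $\kappa(q)\in L^2([1,4])$ be the function $r\mapsto G_r^j(q)$. By \eqref{eq:Gbounds}, it is $O(\rho^{-2})$ and is supported in an interval of length $O(\rho^4)$. Hence $\|\kappa(q)\|\lesssim1$. Moreover, $\kappa(p^{-1}\cdot q)=0$ unless $q\in B(p,4)$ and $|z(q)-z(p)|\lesssim\rho$. This condition is symmetric in $p$ and $q$. When one of the two points is fixed, \eqref{eq:slab} confines the other to a set of measure $O(\rho)$. Schur's test gives $\|U_0\|\lesssim\rho$.

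If $q,q'\in B(0,5)$ and $d(q,q')=\delta\le1$, then their $t$-coordinates differ by $O(\delta)$ and their norms by at most $\delta$. So $\|\kappa(q)-\kappa(q')\|\lesssim\rho^{-6}\delta+\rho^{-2}\delta^{1/2}$. Lemma \ref{lem:orthogonality} therefore holds with $M\approx\rho^{-6}$, and we apply it to $\nu1_{B(c_{Q_0},Cr_{Q_0})}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:P}]
We estimate the contribution of $\{t>0\}$; that of $\{t<0\}$ is treated in the same way. On the upper half of the vertical line over $z$, the measure $\partial_tG^j_r$ equals $(g^j_r)'1_{[0,t_0]}\,dt$ minus an atom at $t_0=t_0(z,r)$ of the same total mass. The half-space $\{x>0\}$ is invariant under vertical translations, so the contribution is
$$
\int x\int_0^{t_0}(g_r^j)'(t)\bigl(1_\Omega(z,t)-1_\Omega(z,t_0)\bigr)\,dt\,dz .
$$
By \eqref{eq:Gbounds}, its absolute value is $\lesssim\rho^{-4}\int_0^{C\rho^4}I^h\,dh$, where
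\begin{gather*}
I^h=\rho^{-2}\int_{Z}|x|\,dz,\qquad D_h=\Omega\triangle(\Omega\cdot(0,h)),\\
Z=Z(p,r)=\{z:|z|<\min(C\rho,r),\ (z,t_0(z,r))\in D_h\}.
\end{gather*}
By Minkowski's inequality, it suffices to show that $\car{I^h}^2\lesssim\rho^{1/6}$ for each fixed $0<h\le C\rho^4$. Here $h$ is measured in the normalized coordinates of each scale.

For $Q\in\cD_k$ and $i\ge0$ let
$$
\mathcal W_Q(i)=\sum\{b_R\,\sigma(R):R\in\cD_{k-i},\ R\subset B(c_Q,Cr_Q)\}.
$$
By Lemma \ref{lem:planes}, $\sum_{Q\subset Q_0}\mathcal W_Q(i)\lesssim\sigma(Q_0)$ uniformly in $i$. Thus it is enough to prove that
\begin{equation}\label{eq:Igoal}
\int_Q\int_1^4(I^h)^2\,dr\,d\sigma(p)\lesssim\rho^{1/6}\,\mathcal W,\qquad\mathcal W=\mathcal W_Q(0)+\mathcal W_Q(j)+\mathcal W_Q(2j).
\end{equation}
By scaling we may take $k=0$. Put
$$
\alpha=\rho^{-2}|Z|,\qquad\omega=\rho^{-2}\int_Z|x|^3\,dz .
$$
Then $(I^h)^2\le\alpha^{4/3}\omega^{2/3}$. By H\"older's inequality, \eqref{eq:Igoal} follows from the two estimates
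\begin{equation}\label{eq:twoestimates}
\int_Q\int_1^4\alpha^4\,dr\,d\sigma\lesssim\mathcal W,\qquad\int_Q\int_1^4\omega\,dr\,d\sigma\lesssim\rho^{1/4}\,\mathcal W .
\end{equation}

We first describe $D_h$. For $q\in\Gamma$, let $q'\in\Gamma$ be the point with $\pi(q')=\pi(q)\cdot(0,-h)$. The map $q\mapsto q'$ preserves $\sigma$, and $z(q')-z(q)$ is parallel to the graph direction $\be$. On the $X_1$-line through $q$, the set $D_h$ is the segment from $q$ to $q'\cdot(0,h)$. Call its length $\lambda(q)$. By \eqref{eq:cone}, $\lambda(q)\le d(q,q')\lesssim\rho^2$. For any admissible $\ell$ we have $\lambda(q)=|\ell(q)-\ell(q')|$, and $|\ell|\le\max(|\ell(q)|,|\ell(q')|)$ on the segment. Let $D_{h,R}$ be the union of these segments over $q\in R$. Taking $\ell=\ell_R$, and recalling that $m+s=7$, we get
\begin{align}
\int_{D_{h,R}}|\ell_R|^3\,dq&\lesssim\rho^7b_R&&\text{for }R\in\cD_{-j},\label{eq:scale1}\\
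\int_R(\rho^{-2}\lambda)^4\,d\sigma&\lesssim b_R\,\sigma(R)&&\text{for }R\in\cD_{-2j}.\label{eq:scale2}
\end{align}
Let $\Theta(p)=\{q\in B(p,C):|z(q)-z(p)|\le C\rho\}$, where $C$ may increase from line to line. By \eqref{eq:slab}, $\sigma\{p:q\in\Theta(p)\}\lesssim\rho$ for each $q\in\Gamma$. Also, since $\partial t_0/\partial r\ge1$, the integral of a nonnegative function over $z\in Z(p,r)$ and $r\in[1,4]$ is at most its Lebesgue integral over $D_h\cap\Theta(p)$.

We turn to the first estimate in \eqref{eq:twoestimates}. The set of points $(z,t_0(z,r))$ with $z\in Z$ has diameter $O(\rho)$, so it meets only boundedly many of the sets $D_{h,R}$ with $R\in\cD_{-j}$. The gradient of $\ell_R$ has length at least one. Arguing as for \eqref{eq:bathtub}, we see that every subset $U$ of a disc of radius $C\rho$ satisfies $|U|^4\lesssim\rho^3\int_U|\ell_R|^3\,dz$. By \eqref{eq:scale1},
$$
\int_1^4\alpha^4\,dr\lesssim\rho^{-5}\sum_{\substack{R\in\cD_{-j}\\c_R\in\Theta(p)}}\int_{D_{h,R}}|\ell_R|^3\,dq\lesssim\rho^2\sum_{\substack{R\in\cD_{-j}\\c_R\in\Theta(p)}}b_R .
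$$
Integration in $p$ contributes another factor $\rho$. Since $\sigma(R)\approx\rho^3$, the result is $\lesssim\mathcal W_Q(j)$.

For the second estimate, note that $|x|\le|\ell_{p,0}(q)|+\lambda(q)$ on the segment starting at $q$. Hence
$$
\int_1^4\omega\,dr\le\int_{\Theta(p)}\rho^{-2}\lambda\,\bigl(|\ell_{p,0}|+\lambda\bigr)^3\,d\sigma .
$$
By \eqref{eq:scale2} and Lemma \ref{lem:planes},
\begin{gather*}
\int_Q\int_{\Theta(p)}(\rho^{-2}\lambda)^4\,d\sigma\,d\sigma(p)\lesssim\rho\,\mathcal W_Q(2j),\\
\int_Q\int_{\Theta(p)}\bigl(|\ell_{p,0}|+\lambda\bigr)^4\,d\sigma\,d\sigma(p)\lesssim\int_Q\gamma_0^4\,d\sigma+\mathcal W_Q(2j)\lesssim\mathcal W .
\end{gather*}
H\"older's inequality with exponents $4$ and $4/3$ now gives the second estimate in \eqref{eq:twoestimates}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:planes}]
Let $\beta_Q=\beta(c_Q,2Ar_Q)$. By Theorem \ref{th:CLY}, $(\beta_Q^s)$ is a Carleson sequence. We first find an admissible $\ell_Q$ with
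\begin{equation}\label{eq:L1planes}
\int_{2B_Q}|\ell_Q|\,d\sigma\lesssim\beta_Q\,r_Q^{m+1}.
\end{equation}
If $\beta_Q$ exceeds a small constant, take $\ell_Q=x_1-x_1(c_Q)$. Otherwise let $\{z\cdot v=c\}$, with $|v|=1$, be a minimizing plane. Half of the mass of $2B_Q$ lies within $C\beta_Qr_Q$ of it. If $|v\cdot\be|\le\frac12$, we apply \eqref{eq:slab} to the component of $v$ orthogonal to $\be$ and get $1\lesssim\beta_Q+|v\cdot\be|$. In either case $|v\cdot\be|\gtrsim1$, and we take $\ell_Q=(z\cdot v-c)/(v\cdot\be)$.

The difference of two admissible functions is an affine function of $z$ that does not depend on $x_1$. By \eqref{eq:slab}, its supremum on a ball centered on $\Gamma$ is bounded by a constant times the $\sigma$-mean of its absolute value on that ball. Let $Q\in\cD_k$. For $\sigma$-almost every $q\in B_Q$, put $Q_k=Q$ and let $Q_i\in\cD_i$ be the cube containing $q$ for $i<k$. Using \eqref{eq:L1planes} on $B(q,2^i)$, we get
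$$
|\ell_{Q_{i+1}}(q)-\ell_{Q_i}(q)|\lesssim2^i(\beta_{Q_i}+\beta_{Q_{i+1}}).
$$
Also $|\ell_{Q_i}(q)|\lesssim2^i$. Hence $|\ell_Q(q)|\lesssim\sum_{i\le k}2^i\beta_{Q_i}$, and Jensen's inequality yields
$$
b_Q\,\sigma(Q)\lesssim\sum_{r_R\le r_Q,\ R\cap B_Q\ne\emptyset}\frac{r_R}{r_Q}\,\beta_R^s\,\sigma(R).
$$
Summing over $Q\subset Q_0$ shows that $(b_Q)$ is a Carleson sequence.

For the last assertion take $k=0$ and $p\in Q$, and write $\varphi_p(q)=\varphi(p^{-1}\cdot q)$. By \eqref{eq:normal},
$$
a\int\varphi_p\,d\sigma=-\int_\Omega\nabla_H\varphi_p\,dq .
$$
If we replace $\Omega$ by $\{\ell_Q>0\}$, the right side becomes a scalar multiple of $\nabla_H\ell_Q$. By \eqref{eq:segments}, the error is $O(b_Q^{1/s})$. Both $a$ and $\nabla_H\ell_Q$ have first component $1$, and $\int\varphi_p\,d\sigma\approx1$. Therefore $|a-\nabla_H\ell_Q|\lesssim b_Q^{1/s}$, and so
$$
|\ell_{p,0}(q)|\lesssim|\ell_Q(q)|+|\ell_Q(p)|+b_Q^{1/s}\qquad\text{for }q\in B(p,A_0).
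$$
Raise this to the power $s$ and integrate in $q$ and $p$.
\end{proof}

\section{Square function estimates and big pieces}\label{sec:bigpieces}

Here we prove the implications (1)$\Rightarrow$(2)$\Leftrightarrow$(3) of Theorem \ref{thmA}. They rest on the following two statements.

\begin{proposition}\label{prop:weak}
If a regular measure $\sigma$ satisfies \eqref{eq:carleson}, then $f\mapsto S(f\sigma)$ is bounded on $L^2(\sigma)$. Moreover,
$$
\sigma\{S\lambda>u\}\lesssim\lambda(\Heis^n)/u
$$
for every finite positive measure $\lambda$ on $\Heis^n$ and every $u>0$.
\end{proposition}

\begin{proposition}\label{prop:bigpieces}
Let $\mu$ be regular. Suppose that $\spt\mu$ has big pieces of supports of regular measures satisfying \eqref{eq:carleson}, with uniform constants. Then $\mu$ satisfies \eqref{eq:carleson}.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmA}, $(1)\Rightarrow(2)\Leftrightarrow(3)$]
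Theorem \ref{thmC} and two applications of Proposition \ref{prop:bigpieces} give (1)$\Rightarrow$(2). Proposition \ref{prop:weak} gives (2)$\Rightarrow$(3). For (3)$\Rightarrow$(2), take $f=1_{B(p_0,3R)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
For $1\le r\le2$,
$$
\Delta_{f\sigma}(p,2^kr)=r^{-m}T_kf(p,r)-(2r)^{-m}T_kf(p,2r)+A_kf(p)\,\Delta_\sigma(p,2^kr).
$$
The $L^2$ bound follows from \eqref{eq:Tk} and Carleson's embedding theorem.

For the weak type bound we may take $u=1$. We have $S\lambda(p)=\|\int K(p,q)\,d\lambda(q)\|$, where the kernel $K$ takes values in $L^2(dr/r)$ and satisfies
$$
\|K(p,q)\|\lesssim d(p,q)^{-m},\qquad\|K(p,q)-K(p,q')\|\lesssim\frac{d(q,q')^{1/2}}{d(p,q)^{m+1/2}}
$$
whenever $d(q,q')\le d(p,q)/2$. Let $F$ be the closed set of all $p\in\spt\sigma$ such that $\lambda(B(p,r))\le r^m$ for every $r$. The $5r$-covering lemma gives $\sigma(\Heis^n\setminus F)\lesssim\lambda(\Heis^n)$. The restriction of $\lambda$ to $F$ has the form $g\sigma$ with $0\le g\lesssim1$.

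Partition $\Heis^n\setminus F$ into Borel sets $U_i$ such that $\dist(U_i,F)\ge r_i$ and $U_i\subset B(p_i,3r_i)$, for some $p_i\in F$ and $r_i>0$. Let $\lambda_i$ be the restriction of $\lambda$ to $U_i$. Let $g_i$ be the multiple of $1_{B(p_i,r_i)}$ with $\int g_i\,d\sigma=\lambda(U_i)$. Then
$$
\Bigl\|\sum_ig_i\Bigr\|^2_{L^2(\sigma)}\le2\sum_i\int g_i\sum_{r_j\le r_i}g_j\,d\sigma\lesssim\sum_i\frac{\lambda(U_i)}{r_i^m}\,\lambda(B(p_i,5r_i))\lesssim\lambda(\Heis^n).
$$
So the $L^2$ bound takes care of the measure $(g+\sum_ig_i)\sigma$.

It remains to show that $\int_FS(\lambda_i-g_i\sigma)\,d\sigma\lesssim\lambda(U_i)$. Outside $B(p_i,6r_i)$ this follows from the H\"older estimate for $K$, because $\lambda_i-g_i\sigma$ has total mass zero. On $F\cap B(p_i,6r_i)$ we have $S\lambda_i\lesssim\lambda(U_i)r_i^{-m}$, while the integral of $S(g_i\sigma)$ over this set is $\lesssim r_i^{m/2}\|g_i\|_{L^2(\sigma)}\lesssim\lambda(U_i)$.
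\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bigpieces}]
Write $N(p;r_1,r_2)=(\int_{r_1}^{r_2}\Delta_\mu(p,r)^2\,\frac{dr}r)^{1/2}$. Given a cube $Q$, choose a measure $\sigma$ as in the hypothesis for the ball $B(c_Q,c_0r_Q)$. The measures $\mu$ and $\sigma$ are comparable on the intersection of their supports. Apply Proposition \ref{prop:weak} to the restriction of $\mu$ to $B(c_Q,Cr_Q)$. This gives a set $F_Q\subset Q$ with
$$
\mu(F_Q)\ge\theta'\mu(Q),\qquad N(p;0,r_Q)\le M\quad\text{for }p\in F_Q,
$$
where $\theta'>0$ and $M$ do not depend on $Q$.

Let $p,p'$ belong to a cube $R$. Then $|\mu(B(p,r))-\mu(B(p',r))|$ is at most $\mu\{q:|d(p,q)-r|\le Cr_R\}$. For $r\ge r_R$ this quantity is $O(r^m)$, and for $r_1\ge r_R$ its integral over $[r_1,4r_1]$ is $O(r_Rr_1^m)$. Summing over dyadic $r_1$, we obtain
\begin{equation}\label{eq:tails}
\int_{r_R}^\infty|\Delta_\mu(p,r)-\Delta_\mu(p',r)|^2\,\frac{dr}r\lesssim1 .
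\end{equation}

Consider the maximal cubes $R\subset Q$ such that $N(p;r_R,r_Q)>M$ for every $p\in R$. They do not meet $F_Q$. By maximality, \eqref{eq:tails} and the boundedness of $\Delta_\mu$, we have $N(p;r_R,r_Q)\le M+C$ on each of them. Likewise $N(p;0,r_Q)\le M+C$ almost everywhere on the rest of $Q$. Therefore the finite quantity
$$
\Lambda_J=\sup_Q\frac1{\mu(Q)}\int_QN(p;2^{-J}r_Q,r_Q)^2\,d\mu(p)
$$
satisfies $\Lambda_J\le(M+C)^2+(1-\theta')\Lambda_J$. Let $J\to\infty$.
\end{proof}

\section{Uniform measures and the weak constant density condition}\label{sec:wcd}

In this section we prove the implications (2)$\Rightarrow$(4)$\Rightarrow$(5) of Theorem \ref{thmA}. The condition $\Delta_\lambda=0$ says only that the density ratios of $\lambda$ are periodic in $\log r$, so the following lemma is needed. Its proof, which closes the section, uses the analytic function of Kirchheim and Preiss \cite{KP} in the form given in \cite{CT}.

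\begin{lemma}\label{lem:uniform}
Let $\lambda\ne0$ be a Radon measure such that, for each $p\in\spt\lambda$, $\Delta_\lambda(p,r)=0$ for almost every $r$. Then $\lambda$ is uniform.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmA}, $(2)\Rightarrow(4)$]
Fix $\eps>0$. We claim that there is $N$ such that the inequality
\begin{equation}\label{eq:smallenergy}
\int_{B(p,Nr)}\int_{r/N}^{Nr}\Delta_\mu(q,r')^2\,\frac{dr'}{r'}\,d\mu(q)\le\frac{r^m}N
\end{equation}
implies \eqref{eq:wcd} for $\mu'=\mu/c$, with some $c\in[C_0^{-1},C_0]$. This suffices, because by \eqref{eq:carleson} and Fubini's theorem the pairs violating \eqref{eq:smallenergy} form a Carleson set.

If the claim fails, take a counterexample $(p_N,r_N)$ for each $N$, and pass to a subsequence along which $\mu_N=\mu_{p_N,r_N}$ converges to a measure $\lambda$. For $\psi\in C_c((0,\infty))$, the function $\int\Delta_{\mu_N}(q,r)\psi(r)\,dr$ is the integral against $\mu_N$ of a fixed continuous, compactly supported function of $d(q,\cdot)$. Hence it converges locally uniformly in $q$ to $\int\Delta_\lambda(q,r)\psi(r)\,dr$. By \eqref{eq:smallenergy}, the limit vanishes on $\spt\lambda$. Lemma \ref{lem:uniform} shows that $\lambda$ is uniform, with some constant $c\in[C_0^{-1},C_0]$. Consequently $\mu_N(B(q,r))-cr^m\to0$ uniformly for $q\in\spt\mu_N\cap B(0,1)$ and $r\le1$, which is a contradiction.
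\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}, $(4)\Rightarrow(5)$]
Call a cube $Q$ {\it $N$-good} if there is a measure $\mu'$ with support $E$, regular with constant $C_1$, such that
$$
|\mu'(B(q,r))-r^m|\le r_Q^m/N\qquad\text{for }q\in E\cap B(c_Q,Nr_Q),\ r\le Nr_Q .
$$
By (4), for each $N$ the cubes that are not $N$-good form a Carleson family. If $Q_N$ is $N$-good and $p_N\in Q_N$, then the corresponding measures $\mu'_{p_N,r_{Q_N}}$ subconverge to a uniform measure as $N\to\infty$.

Fix $\eps>0$ with $4\eps^2\le\hbar$. Call $Q$ {\it settled} if $b\beta(p,2^ir_Q)\le\eps$ for all $p\in Q$ and $0\le i<K$. We claim that $K$, and then $N\ge K$ and $J$, can be chosen so that:
\begin{itemize}
\item[(a)] a $K$-good child of a settled cube is settled;
\item[(b)] an $N$-good cube has a settled descendant at most $J$ generations below it.
\end{itemize}

Suppose that (a) fails for every $K$. Then there are $K$-good cubes $Q$ and points $p\in Q$ with $b\beta(p,r_Q)>\eps$ and $b\beta(p,2^ir_Q)\le\eps$ for $1\le i\le K$. Let $\lambda$ be a uniform limit as above. For some unit vector $e$, the cone $\lambda_\infty$ satisfies $|z\cdot e|\le2\eps$ almost everywhere in $B(0,1)$. By Theorem \ref{th:Merlo}(b), $\lambda$ is flat. Hence $b\beta(p,r_Q)\to0$ along the subsequence, a contradiction.

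For (b), fix $\delta>0$. By Theorem \ref{th:Merlo}(a), the support of a uniform measure is arbitrarily flat in suitable small balls near any of its points. By compactness, if $N$ is large, then for every $N$-good cube $Q$ there is a ball $B(q,r)\subset B(c_Q,c_0r_Q)$ with $q\in E$, $r\ge r_Q/N$ and $b\beta(q,r)\le\delta$. Choose a cube $R\subset B(q,r/2)$ of size comparable to $2^{-K}r$, with $2^Kr_R\le r/2$. If $\delta$ is a small multiple of $2^{-K}\eps$, then $R$ is settled. This proves (b).

Call a settled cube {\it fresh} if its parent is not settled. By (a), between any two nested fresh cubes there is a cube that is not $K$-good. So the number of fresh cubes inside $Q_0$ containing a given point exceeds the number of such non-good cubes by at most one. It follows that the fresh cubes form a Carleson family. By (b), an unsettled $N$-good cube has a fresh descendant at most $J$ generations below it. Hence the unsettled cubes form a Carleson family, and $\{b\beta>2\eps\}$ is a Carleson set.
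\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:uniform}]
By right continuity, $\Delta_\lambda(p,r)=0$ for all $p\in\spt\lambda$ and all $r$. For $p,q\in\spt\lambda$ we then have
$$
\lambda(B(p,r))=2^{-km}\lambda(B(p,2^kr))\le\lambda\bigl(B(q,r+2^{-k}d(p,q))\bigr).
$$
Letting $k\to\infty$ shows that $h(r)=\lambda(B(p,r))$ does not depend on $p\in\spt\lambda$. Since $h(2r)=2^mh(r)$, the measure $\lambda$ is regular. It remains to prove that $h(r)/r^m$ has a limit as $r\to0$.

For $\tau>0$, the function $u(p)=\int\exp(-\tau\|q^{-1}\cdot p\|^4)\,d\lambda(q)$ is real analytic, and on $\spt\lambda$ it equals a constant $c\approx\tau^{-m/4}$. At a fixed point outside the support it decays exponentially in $\tau$. So we can fix $\tau$ for which $u$ is not constant. The horizontal vector fields generate the Lie algebra, so some iterated horizontal derivative of $u-c$ does not vanish identically on $\spt\lambda$. Choosing one of least order, we obtain a smooth function $v$ that vanishes on $\spt\lambda$ and a point $p\in\spt\lambda$ with $\nabla_Hv(p)\ne0$.

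Let $\lambda'$ be a subsequential limit of $\lambda_{p,2^{-k}}$ as $k\to\infty$. It is supported in the vertical plane $V=\{z\cdot\nabla_Hv(p)=0\}$, and $\lambda'(B(q,r))=h(r)$ for all $q\in\spt\lambda'$. Lebesgue measure on $V$ is uniform, and $\lambda'$ has a bounded density with respect to it. The Lebesgue differentiation theorem in $V$ shows that $\lim_{r\to0}h(r)/r^m$ exists.
\end{proof}

\section{Bilateral flatness and Semmes surfaces}\label{sec:semmes}

By Theorem \ref{th:FOR}, the next proposition gives the implication (5)$\Rightarrow$(1), and so completes the proof of Theorem \ref{thmA}.

\begin{proposition}\label{prop:semmes}
A regular set $E$ satisfying the bilateral weak geometric lemma has big pieces of Semmes surfaces with uniform constants.
\end{proposition}

\begin{proof}
Let $\mu$ be a regular measure with support $E$. Fix $p_0\in E$ and $R_0=2^{k_0}$, and let $\eps>0$ be small in terms of $n$. For $k\le k_0$, let $\cN_k$ be a maximal $2^k$-separated subset of $E$. We regard these nets as disjoint. A point $a\in\cN_k$ has {\it generation} $k$. We put $r_a=2^k$ and let $U_a$ be the open ball with center $a$ and radius $4r_a$.

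Call $a$ {\it flat} if $k<k_0$ and $b\beta(a,10^3r_a)<10^{-3}\eps$. In that case, let $\ell_a$ be a signed distance function to a vertical plane realizing this inequality. The hypothesis gives
\begin{equation}\label{eq:packing}
\sum\{r_a^m:a\text{ not flat},\ a\in B(q,5R),\ r_a\le R\}\lesssim R^m\qquad(q\in\Heis^n,\ R>0).
\end{equation}
Let $F$ be the set of $p\in E\cap B(p_0,R_0)$ such that $d(p,a)<60r_a$ for at most $N$ points $a$ that are not flat. It is compact. By \eqref{eq:packing} and Chebyshev's inequality, we can fix $N$, independently of $p_0$ and $R_0$, so that $\mu(F)\ge\frac12\mu(B(p_0,R_0))$.

Let $\cC$ consist of the net points $a$ with $\dist(a,F)\le41r_a$ which either are not flat or satisfy $\dist(a,F)>19r_a$. Choose a vertical plane $V_0$ through $p_0$ and put
$$
\Sigma=V_0\cup F\cup\bigcup_{a\in\cC}\partial U_a .
$$
Small spheres accumulate only on $F$, so $\Sigma$ is closed. We show that it is a Semmes surface.

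First, for every ball $B(q,R)$,
\begin{equation}\label{eq:overlap}
\#\{a\in\cC:r_a\ge R,\ \overline{U_a}\cap B(q,R)\ne\emptyset\}\le N+C .
\end{equation}
Indeed, all these points satisfy $d(q,a)\le5r_a$. Those with $\dist(a,F)>19r_a$ have $14r_a<\dist(q,F)\le46r_a$, so there are boundedly many of them. Among the others, choose $a_0$ of least generation and $p\in F$ with $d(p,a_0)\le41r_{a_0}$. Each of them then satisfies $d(p,a)\le51r_a$, so there are at most $N$.

The balls $B(a,r_a/3)$ with $19r_a<\dist(a,F)\le41r_a$ have bounded overlap. Combining this with \eqref{eq:packing} for the small spheres, and using \eqref{eq:overlap} for the large ones, we get $\cH^m(\Sigma\cap B(q,R))\lesssim R^m$.

Next, every ball contains a ball of comparable radius that misses $\Sigma$. The sets $E$ and $V_0$ are regular of dimension less than $2n+2$, hence porous. So we may first pass to a ball of comparable radius $R'$ at distance at least $4R'$ from $E\cup V_0$. By \eqref{eq:overlap}, this ball meets boundedly many of the spheres, and we avoid them one at a time.

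Say that two balls are {\it separated} if no component of $\Heis^n\setminus\Sigma$ meets both. By the last paragraph, it suffices to find two separated balls of radius comparable to $r$ in each $B(p,r)$ with $p\in\Sigma$. If $p\in V_0$ or $r\ge CR_0$, we use the two sides of $V_0$. If $p\in\partial U_a$ and $r\le100r_a$, we use the two sides of $\partial U_a$. In all other cases $B(p,r)$ contains a ball of radius $r/2$ centered on $F$, and the following lemma applies.
\end{proof}

\begin{lemma}\label{lem:separation}
If $p\in F$ and $R=2^j$ with $j\le k_0-3$, then $B(p,30R)$ contains two separated balls of radius comparable to $R$.
\end{lemma}

\begin{proof}
Choose $a\in\cN_j$ with $d(a,p)<R$. If $U_b\cap U_a\ne\emptyset$ for some $b\in\cC$ with $r_b\in\{R/2,R\}$, then the sphere $\partial U_b$ provides the two balls. Assume that there is no such $b$. In particular $a\notin\cC$, so $a$ is flat. With $e_a=\nabla_H\ell_a$, let $B^\pm$ be the balls of radius $R/2$ centered at $a\cdot(\pm2Re_a,0)$. They lie in $U_a$, at distance more than $R$ from $E$, and $\pm\ell_a>0$ on $B^\pm$. Suppose that a path $\Lambda\subset\Heis^n\setminus\Sigma$ joins a point $q^+\in B^+$ to a point $q^-\in B^-$.

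Let $b\in\cC$ be a point of least generation $k$ such that $q^+\in U_b$. Such a point exists, because no point of $\cN_{k_0}$ is flat. Since $4r_b>R$, our assumption gives $k>j$. The path cannot cross the spheres of $\Sigma$. Hence $\Lambda\subset U_b\subset B(p,10\cdot2^k)$, and
\begin{equation}\label{eq:avoid}
\Lambda\cap U_{b'}=\emptyset\qquad\text{for every }b'\in\cC\text{ of generation less than }k .
\end{equation}
We also note the following. If $c\in E$ and $0<\dist(c,F)\le20\cdot2^k$, there is a net point $b'$ with
\begin{equation}\label{eq:whitney}
d(c,b')<r_{b'},\qquad20r_{b'}<\dist(c,F)\le40r_{b'},
\end{equation}
and this point belongs to $\cC$ and has generation less than $k$. Since $\Lambda$ misses $F$, it follows from \eqref{eq:avoid} that $\Lambda\cap E=\emptyset$.

Call a net point $c$ {\it active} if its generation is less than $k$ and $U_c$ meets $\Lambda$. We claim that active points are flat. Such a point has $\dist(c,F)\le12\cdot2^k$. If $\dist(c,F)>41r_c$, then the point $b'$ in \eqref{eq:whitney} has $r_{b'}\ge2r_c$, so $U_c\subset U_{b'}$, contrary to \eqref{eq:avoid}. Thus $\dist(c,F)\le41r_c$. As $c\notin\cC$ by \eqref{eq:avoid}, the point $c$ is flat.

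We now choose the signs of the functions $\ell_c$. Let $c,c'$ be flat, with $r_{c'}\in\{r_c,2r_c\}$ and $d(c,c')\le100r_c$. Near $c$, the plane of $c$ is within $\eps r_c$ of $E$, and hence within $3\eps r_c$ of the plane of $c'$. So one of the functions $\ell_c-\ell_{c'}$ and $\ell_c+\ell_{c'}$ is $O(\eps r_c)$ on $B(c,200r_c)$. Call $c$ and $c'$ {\it coherent} if it is the first.

For each active $c$ of generation $i<k-1$, choose a parent $\hat c\in\cN_{i+1}$ with $d(c,\hat c)<2^{i+1}$. Then $U_c\subset U_{\hat c}$, so $\hat c$ is active. The active points of generation $k-1$ are within $24\cdot2^{k-1}$ of each other, and we make them all coherent with one of them. Descending through the generations, we make each active point coherent with its parent. By induction, active points $c,c'$ of the same generation with $d(c,c')\le100r_c$ are coherent. Indeed, their parents are within $52r_{\hat c}$ of each other, so the gradients of $\ell_c$ and $\ell_{c'}$ differ by $O(\eps)$.

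Say that an active point $c$ {\it sees} $q\in\Lambda$ if $d(q,c)<20r_c$ and $\dist(q,E)>r_c/2$. In that case $|\ell_c(q)|\ge r_c/4$. Every $q\in\Lambda$ is seen by some point. If $2^i\le\dist(q,E)<2^{i+1}$ with $i<k$, take $c\in\cN_i$ with $d(q,c)<3\cdot2^i$. If $\dist(q,E)\ge2^k$, take the ancestor of $a$ in generation $k-1$.

Suppose that $c$ and $c'$ both see $q$, with $r_c\le r_{c'}$. Then $r_{c'}<40r_c$, and the ancestor of $c$ in the generation of $c'$ is within $42r_{c'}$ of $c'$. Coherence gives $|\ell_c(q)-\ell_{c'}(q)|\lesssim\eps r_c$. So the sign of $\ell_c(q)$ does not depend on which point $c$ sees $q$. Since seeing is an open condition, this sign is locally constant on $\Lambda$. But $a$ sees both $q^+$ and $q^-$ and assigns them opposite signs. This contradiction shows that $B^+$ and $B^-$ are separated.
\end{proof}

\section{Rectifiable measures and tangent measures}\label{sec:rectifiable}

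We use two further results. Both concern a Radon measure $\mu$ whose lower and upper $m$-densities are positive and finite almost everywhere. By a {\it tangent} of $\mu$ at $p$ we mean a limit of $\mu_{p,r_i}$ with $r_i\to0$.

The first result is Preiss' translation principle, proved for metric groups by Mattila \cite{Ma}. At $\mu$-almost every $p$, if $\lambda$ is a tangent and $q\in\spt\lambda$, then $\lambda_{q,1}$ is a positive multiple of a tangent at $p$. The second is Merlo's Marstrand--Mattila criterion \cite[Theorem 3]{Me2}. If all tangents are flat at $\mu$-almost every point, then $\mu$ is concentrated on countably many $C^1_\Heis$ hypersurfaces.

\begin{proof}[Proof of Theorem \ref{thmB}]
Assume (1). Then $\mu$ is concentrated on countably many intrinsic Lipschitz graphs, and $\mu\ll\cH^m$ because its upper density is finite. Let $\lambda$ be the restriction of $\mu$ to $B(0,R+2)$. By Theorem \ref{thmC} and Proposition \ref{prop:weak}, $S\lambda$ is finite $\cH^m$-almost everywhere on each graph. Since $\Delta_\mu(p,r)=\Delta_\lambda(p,r)$ for $p\in B(0,R)$ and $r\le1$, we obtain (2).

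Now assume (2) or (3). We show that at almost every $p$ all tangents are flat. This gives (1) by Merlo's criterion, and (3) by compactness of the family $\mu_{p,r}$ as $r\to0$.

Fix a typical point $p$, with lower density $\theta>0$. Either hypothesis implies that every tangent $\lambda$ at $p$ has $\Delta_\lambda(0,r)=0$ for almost every $r$. By the translation principle and Lemma \ref{lem:uniform}, every tangent is uniform. By the same principle and Theorem \ref{th:Merlo}(a), at least one tangent is flat.

Fix a compactly supported continuous function $\phi\ge1_{B(0,1)}$ and put
$$
\Phi(\lambda)=\min_{|e|=1}\int\phi\,(z\cdot e)^2\,d\lambda .
$$
This functional, taken from \cite{Me1}, is continuous under weak convergence and vanishes on flat tangents. By Theorem \ref{th:Merlo}(b), a tangent $\lambda$ is flat whenever $\Phi(\lambda_{0,r})\le\theta\hbar$ for all $r\ge1$. It therefore suffices to prove that $\Phi(\mu_{p,r})\to0$ as $r\to0$.

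If not, choose $0<\eta<\theta\hbar$ smaller than $\limsup_{r\to0}\Phi(\mu_{p,r})$. Choose $R_i\to0$ such that $\mu_{p,R_i}$ converges to a flat measure. For large $i$, let $r_i$ be the largest $r<R_i$ with $\Phi(\mu_{p,r})=\eta$. Since flat tangents are invariant under dilations, $R_i/r_i\to\infty$. A subsequential limit $\lambda$ of $\mu_{p,r_i}$ then satisfies $\Phi(\lambda_{0,r})\le\eta$ for all $r\ge1$, and so it is flat. This contradicts $\Phi(\lambda)=\eta$.
\end{proof}

\section{Almost orthogonality on regular sets}\label{sec:orthogonality}

\begin{proof}[Proof of Lemma \ref{lem:orthogonality}]
Let $\mathbb E_l$ be the conditional expectation with respect to $\cD_l$, and put $f_l=\mathbb E_lf-\mathbb E_{l+1}f$. Then $f=\sum_lf_l$ is an orthogonal decomposition in $L^2(\mu)$.

Let $l<k$. Since $f_l$ has mean zero on each cube of $\cD_{l+1}$, the H\"older condition gives
$$
\|U_kf_l(p)\|\lesssim M2^{(l-k)/2}\,2^{-km}\int_{B(p,C2^k)}|f_l|\,d\mu .
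$$
Hence $\|U_kf_l\|_{L^2}\lesssim M2^{(l-k)/2}\|f_l\|_{L^2}$.

Let $l\ge k$. The function $f_l$ is constant on each cube of $\cD_l$, and $U_k1=0$. So $U_kf_l(p)=0$ unless $B(p,4\cdot2^k)$ meets two such cubes. In that case, $U_kf_l(p)$ depends only on the values of $f_l$ at points lying within $8\cdot2^k$ of a cube other than their own. By \eqref{eq:smallboundary}, $\|U_kf_l\|_{L^2}\lesssim M2^{-\eta(l-k)/2}\|f_l\|_{L^2}$.

Together with $\|U_k\|\le\rho$, these estimates show that, for some $\eta'>0$,
$$
\|U_kf_l\|_{L^2}\lesssim\min\bigl(\rho,M2^{-\eta'|k-l|}\bigr)\|f_l\|_{L^2}.
$$
The sum of $\min(\rho,M2^{-\eta'|i|})$ over $i\in\Z$ is $O(\rho\log(2M/\rho))$. The lemma now follows from Young's inequality for convolutions on $\Z$.
\end{proof}

\end{document}
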